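\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,hyperref}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title[The lifting principle in large characteristic]{The lifting principle for canonical stability indices in large characteristic}
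\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $r_n$ be the $n$-th canonical stability index over $\bC$. Chen and Liu proved that the $l$-canonical map of a complex $n$-fold of sufficiently large volume is birational for all $l\geq r_{n-1}$. We prove this over every algebraically closed field whose characteristic exceeds a constant depending only on $n$. The bound is the same number $r_{n-1}$, it is again optimal, and the volume threshold is independent of the field. We also prove the version for large geometric genus. Both results follow from an extension theorem for pluricanonical forms of every degree $l\geq2$, which fails in small characteristic. Neither resolution of singularities nor the minimal model program is assumed in positive characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A smooth projective variety is of general type if its canonical divisor is big.

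For such a variety $V$, the {\em canonical stability index} $r_s(V)$ is the least $r\geq1$ such that $\varphi_l=\Phi_{|lK_V|}$ is birational onto its image for all $l\geq r$. Hacon--McKernan \cite{HM06}, Takayama \cite{Tak06} and Tsuji \cite{Tsu06} showed that $r_s$ has a finite maximum $r_n$ on complex $n$-folds. Let $r_n^+$ be the maximum on those with $p_g>0$. Both sequences are non-decreasing, with $r_1=r_1^+=3$ and $r_2=r_2^+=5$ (\cite{Bom73}). In this paper $r_n$ and $r_n^+$ always denote the constants over $\bC$.

Answering a question of McKernan, Chen and Liu \cite[Theorem 1.1]{CL} established a {\em lifting principle}: a complex $n$-fold of general type with large volume (resp.\ large $p_g$) has $r_s\leq r_{n-1}$ (resp.\ $r_s\leq r_{n-1}^+$). Their proof applies resolution, finite generation, Kawamata--Viehweg vanishing and the canonical bundle formula to the $n$-fold itself. In positive characteristic these tools are unknown or false. Varieties of large volume are unbounded, so one cannot recover the tools by spreading out from characteristic zero. We show that the principle holds nevertheless.

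\begin{thm}\label{main}
For any integer $n\geq2$ there is a constant $\fN(n)$ with the following property. Assume $p>\fN(n)$, and let $V$ be a smooth projective $n$-fold of general type over $k$ with $\vol(V)>\fN(n)$ (resp.\ $p_g(V)>\fN(n)$). Then
$$r_s(V)\leq r_{n-1}\quad(\text{resp. } r_s(V)\leq r_{n-1}^+).$$
\end{thm}

Theorem \ref{main} contains the theorem of Chen and Liu. Indeed, $\vol$ and $p_g$ do not drop under reduction modulo $p$, and the birationality of a given $\varphi_l$ is a constructible condition.

Over $\bC$, the volume statement was obtained earlier for $n=3$ by Todorov \cite{Tod07} and for $n=4$ by Chen--Jiang \cite{CJ17}. Lacini \cite{Lac} gave a weaker bound for all $n$. Wang \cite{Wan} repaired the fibration theorem used in \cite{CL}, and Liu \cite{Liu} treated stable minimal models. In characteristic $p$, the case $n=2$ is due to Ekedahl \cite{Eke88}. There are also birationality bounds for varieties with a separable generically finite Albanese map \cite{ZhY} and for certain threefolds \cite{ZhL}. We know of no earlier lifting principle in characteristic $p$ for any $n\geq3$.

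The bounds in Theorem \ref{main} are attained in every large characteristic.

\begin{eg}\label{product}
Take a complex $(n-1)$-fold with $r_s=r_{n-1}$ (resp.\ with $r_s=r_{n-1}^+$ and $p_g>0$). For every large $p$ it has a smooth reduction $X$ over $\overline{\mathbb F}_p$ with $r_s(X)\geq r_{n-1}$ (resp.\ $r_s(X)\geq r_{n-1}^+$ and $p_g(X)>0$). If $C$ is a non-hyperelliptic curve, then $r_s(X\times C)=r_s(X)$. The volume (resp.\ geometric genus) of $X\times C$ tends to infinity with $g(C)$.
\end{eg}

This gives the principle in the form of an equality over $k$.

\begin{thm}\label{equality}
Fix $n\geq1$. If $p$ and $L$ exceed a constant depending only on $n$, then
$$r_n=\max\{r_s(X)\mid\dim X=n\}=\max\{r_s(V)\mid\dim V=n+1,\ \vol(V)>L\},$$
where $X$ and $V$ are smooth projective varieties of general type over $k$. The same holds for $r_n^+$, with the conditions $p_g(X)>0$ and $p_g(V)>L$.
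\end{thm}

\begin{cor}\label{hodge}
After enlarging $\fN(n)$, the inequality $r_s(V)\leq r_{n-1}$ also holds if $p>\fN(n)$ and one of $h^j(\OO_V)$, $h^0(\Omega_V^j)$, $|\chi(\OO_V)|$ exceeds $\fN(n)$.
\end{cor}

All of this rests on the following extension theorem. Its complex counterpart, for reduced fibers, is the combination of \cite[Theorem 1.5]{CL} with the main theorem of \cite{Wan}.

\begin{thm}\label{key}
For any integers $n,a\geq2$ there is a constant $\fN=\fN(n,a)$ with the following property. Assume that $k$ is uncountable and $p>\fN$. Let $V$ be a smooth projective $n$-fold of general type with $\max\{\vol(V),p_g(V)\}>\fN$. Then there are a smooth projective morphism $f:V'\to T$ of smooth varieties, with connected fibers of dimension $d<n$ and with $V'$ birational to $V$, and a countable union $T_1\subset T$ of proper closed subsets, such that any two distinct fibers $X,X'$ over $T\setminus T_1$ satisfy the following.
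\begin{itemize}
\item[(1)] If $d>0$, then $X$ is of general type, has a projective embedding of degree at most $\fN$, and $r_s(X)\leq r_d$. If moreover $p_g(V)>0$, then $r_s(X)\leq r_d^+$.
\item[(2)] For every $l\geq2$ the restriction map
$$H^0(V,lK_V)\to H^0(\omega_{V'}^l/\cI_X^a\omega_{V'}^l)\oplus H^0(\omega_{V'}^l/\cI_{X'}^a\omega_{V'}^l)$$
is surjective.
\end{itemize}
\end{thm}

The hypothesis on $p$ cannot be removed from Theorem \ref{key} (Example \ref{wild}). We do not decide whether it can be removed from Theorem \ref{main} when $n\geq3$. Our constants are not effective.

Here is an outline of the proof. The fibers of $f$ are base loci of pluricanonical forms with high multiplicity at a very general point, as in \cite{EKL95,HK03,AI20,Lac,Wan}. The differentiation lemma behind those papers requires characteristic zero. We replace it by Lemma \ref{compare}, which uses the Frobenius trace on the canonical ring, and in Section 3 we obtain a separable fibration with bounded fibers. The restriction of the canonical ring to a fiber is stable under the trace, up to a small error supported on one divisor. In Section 4 an induction modeled on Siu's \cite{Siu98} shows that this divisor is bounded, and then Hara's method \cite{Har98} shows that all forms of degree at least two extend. Results from characteristic zero are applied only to the fibers.

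\section{Preliminary}

\subsection{The trace map.}
We always write $q=p^e$ with $e\geq1$, and $\mathbf1=(1,\dots,1)$. On a smooth $n$-fold the trace $\Tr^e:\Fr^e_*\omega\to\omega$ of Frobenius is surjective and is determined by the function field. In local coordinates,
\begin{equation}\label{trace}
\Tr^e(\lambda z^\gamma dz)=\lambda^{1/q}z^{(\gamma+\mathbf1)/q-\mathbf1}dz\qquad(\lambda\in k),
\end{equation}
where the right side is zero if the exponent is not integral. Twisting gives maps
$$\Tr^e:H^0((1+q(l-1))K)\to H^0(lK).$$
They send sections vanishing on a Frobenius power $\fc^{[q]}$ to sections vanishing on the ideal $\fc$. At a closed point $x$ we have
\begin{equation}\label{order}
\ord_x\Tr^e(s)\geq \frac{\ord_x(s)}q-n,\qquad \fm_x^{q(n+\nu-1)}\subset(\fm_x^\nu)^{[q]}.
\end{equation}
The following argument is standard (cf.\ \cite{Sch14}).

\begin{lemma}\label{generate}
Let $X$ be a smooth projective $d$-fold, $H$ a very ample divisor, $P$ a divisor and $\Gamma\geq0$ a $\bQ$-divisor with $P-\Gamma-dH$ ample. For $e\gg0$, the space $\Tr^eH^0(K_X+qP-\lceil q\Gamma\rceil)$ generates $\fb\otimes\OO_X(K_X+P)$ for an ideal $\fb$ with $\fb^q\supset\OO_X(-\lceil q\Gamma\rceil)$. In particular, this space is nonzero.
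\end{lemma}

\begin{proof}
By Serre vanishing, $\Fr^e_*\OO_X(K_X+qP-\lceil q\Gamma\rceil)$ is $0$-regular with respect to $H$ for $e\gg0$. Hence it is globally generated. Define $\fb$ by its image under $\Tr^e$. Write a local equation of $\lceil q\Gamma\rceil$ as $\sum h_\gamma^qz^\gamma$, with all entries of $\gamma$ less than $q$. Then $h_\gamma\in\fb$ by \eqref{trace}.
\end{proof}

\subsection{Generic points and base loci.}\label{generic}
Let $V$ be a smooth projective $n$-fold of general type over an uncountable $k$. Put $R_l=H^0(V,lK_V)$ and $R=\bigoplus R_l$. Fix a countable algebraically closed field of definition $k_0$. A closed point of a variety defined over $k_0$ is {\em generic} if it lies in no proper closed subset defined over $k_0$. Any two generic points are conjugate under $\operatorname{Aut}(k/k_0)$. If an irreducible subvariety contains one generic point, then its very general points are generic.

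Since $K_V$ is big, for any finite subscheme $\xi$ supported at generic points the map $R_l\to\OO_\xi$ is surjective for all $l\gg0$. Here and below we trivialize $K_V$ near $\xi$.

If $R_l$ separates any two generic points, and separates tangent vectors at them, then $\varphi_l$ is birational. Indeed, it is generically finite and separable, and its fiber through a generic point consists of generic points.

For $s\in R_l$ with $l>0$, put $\mu_x(s)=\ord_x(s)/l$. For $x$ generic and $\tau>0$, let $B_x(\tau)$ be the common zero set of all $s$ with $\mu_x(s)\geq\tau$. Taking powers, we can cut it out by finitely many such sections of one degree. The number $b(\tau)=\dim_xB_x(\tau)$ is independent of $x$ and non-decreasing in $\tau$. Its jumping values are the successive minima of \cite{AI20}. Put
$$\varepsilon=\sup\{\tau\mid b(\tau)=0\}>0.$$
The next two lemmas adapt the method of Musta\c t\u a--Schwede \cite{MS14}; see also \cite{Mur}.

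\begin{lemma}\label{interpolate}
Let $s_1,\dots,s_r\in R$ be homogeneous of positive degree, and let $\Sigma$ be a finite set of generic points which are isolated common zeros of these sections. There is an $N_0$ such that the following hold for every ideal $\fc$ with $\OO_V/\fc$ supported on $\Sigma$. Degrees of monomials are taken in $R$.
\begin{itemize}
\item[(1)] If all monomials in $s_1,\dots,s_r$ of degree at least $N$ lie in $\fc$, then $R_l\to\OO_V/\fc$ is surjective for $l\geq N+N_0$.
\item[(2)] If, for every $q$, all monomials of degree at least $\alpha q$ lie in $\fc^{[q]}$, then $R_l\to\OO_V/\fc$ is surjective for $l>\alpha+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J=(s_1,\dots,s_r)\OO_{V,\Sigma}$. Choose $N_0$ so that $R_l\to\OO_{V,\Sigma}/J$ is onto for $l\geq N_0$. In (1), the $J$-adic filtration of $\OO_V/\fc$ is finite, and each graded piece is generated over $\OO_{V,\Sigma}/J$ by monomials of degree less than $N$. This proves (1). For (2), apply (1) to $\fc^{[q]}$ in degree $1+q(l-1)$ with $q\gg0$, and take the trace.
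\end{proof}

\begin{lemma}\label{jets}
Let $x\neq y$ be generic points.
\begin{itemize}
\item[(1)] For $\tau<\varepsilon$ there is an $N_0$ such that $R_l\to\OO_V/\fm_x^\nu$ is onto whenever $l\geq\nu/\tau+N_0$.
\item[(2)] $R_l\to\OO_V/\fm_x^\nu\oplus\OO_V/\fm_y^\nu$ is onto whenever $l-1>2(n+\nu)/\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{interpolate}(1) to sections $s_{x,\iota}$ cutting out $B_x(\tau)$.

For (2), take $\tau'<\tau<\varepsilon$ and a section $u$ vanishing at $y$ but not at $x$. By (1), we can correct a section of large degree which is nonzero at $y$ by a multiple of $u$, and obtain $u_x$ with $u_x(y)\neq0$ and $\mu_x(u_x)\geq\tau'$. Define $u_y$ and $s_{y,\iota}$ symmetrically, and take powers to make all degrees equal. The sections $s_{x,\iota}u_y$ and $s_{y,\iota}u_x$ have $x$ and $y$ as isolated common zeros, and satisfy $\mu_x,\mu_y\geq\tau'/2$. By \eqref{order}, Lemma \ref{interpolate}(2) applies with $\alpha=2(n+\nu)/\tau'$.
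\end{proof}

The following is our substitute for the differentiation lemma.

\begin{lemma}\label{compare}
Let $m_0$ be an integer with $m_0-1>n/\varepsilon$. Let $x,y$ be generic points with $y\in B_x(\tau_0)$. Then every nonzero $s\in R_N$, $N>0$, satisfies
$$\mu_x(s)\leq\tau_0+\big(n+(m_0+1)\tau_0\big)\mu_y(s).$$
\end{lemma}

\begin{proof}
Take $\lambda>0$ with $\lambda\mu_y(s)<1$. Put $\sigma=s^{\lfloor\lambda q/N\rfloor}$ and $l=\lceil\lambda\rceil+m_0$. Since $\ord_y\sigma<q$, we have $\sigma\notin\fm_y^{[q]}$. By \eqref{trace} there is a germ $g$ at $y$ with $\Tr^e(\sigma g)(y)\neq0$, and this condition depends only on $g$ modulo $\fm_y^{nq}$.

We have $1+q(l-1)-\deg\sigma\geq q(m_0-1)$. By Lemma \ref{jets}(1), for $q\gg0$ we can take $g\in R$ of degree $1+q(l-1)-\deg\sigma$. Then $\Tr^e(\sigma g)\in R_l$ does not vanish at $y\in B_x(\tau_0)$, so its order at $x$ is less than $l\tau_0$. Using \eqref{order} and letting $q\to\infty$, we get
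$$\lambda\mu_x(s)-n\leq(\lambda+1+m_0)\tau_0.$$
Divide by $\lambda$ and let $1/\lambda$ decrease to $\mu_y(s)$.
\end{proof}

\subsection{Bounded sequences.}\label{bounded}
We compare with characteristic zero by means of ultraproducts (cf.\ \cite{Scho10}). Fix a non-principal ultrafilter on the positive integers. ``For almost all $i$'' means for all $i$ in some member of it. A sequence of positive numbers is {\em bounded} if it is below some constant for almost all $i$, and otherwise it {\em tends to infinity}. A bounded sequence of positive integers is constant for almost all $i$. A {\em fixed} number is one independent of $i$.

We use the following diagonal principle. If a statement $P_i(\nu)$ holds for almost all $i$ for each fixed $\nu$, then $P_i(\nu_i)$ holds for almost all $i$ for some $\nu_i\to\infty$. One takes the largest $\nu_i\leq i$ for which it holds.

Let $k_i$ be fields of characteristic $p_i\to\infty$. Their ultraproduct $k_\infty$ has characteristic zero, and it is algebraically closed if the $k_i$ are. Consider finitely many projective varieties, coherent sheaves, sections and rational maps over $k_\infty$. They have a model over a finitely generated subring $\Lambda\subset k_\infty$, which we may take smooth over $\bZ$. The inclusion of $\Lambda$ is induced by homomorphisms $\Lambda\to k_i$, defined for almost all $i$, and base change gives data over $k_i$. We call a sequence of data obtained in this way {\em bounded}, and we call the original data its {\em limit}.

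A nonzero element of $\Lambda$ remains nonzero in almost all $k_i$. Hence a constructible property holds for the limit if and only if it holds for almost all $i$. This applies to smoothness, geometric integrality, simple normal crossings, (very) ampleness, birationality of a map, and the dimension of a cohomology group. In particular, a bounded sequence of sheaves has bounded Castelnuovo--Mumford regularity. By generic base change, direct images preserve boundedness, and $H^0(X_\infty,\mathcal F_\infty)$ is the ultraproduct of the $H^0(X_i,\mathcal F_i)$. So every sequence of sections of a bounded sequence of sheaves is bounded.

From now on we omit the index $i$, and assertions about sequences are meant for almost all $i$. In the next three lemmas the $k_i$ are algebraically closed, $X$ is a bounded sequence of smooth projective varieties of dimension $d>0$, and $K=K_X$. We do not assume that bigness passes to the limit.

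\begin{lemma}\label{growth}
If $X$ is of general type, then there is a very ample divisor $A$ on $X_\infty$ such that $\sup_r h^0(X_\infty,rK+A)=\infty$.
\end{lemma}

\begin{proof}
If $K_{X_\infty}$ is pseudo-effective and not numerically equivalent to its negative part $N_\sigma(K_{X_\infty})$, this is Nakayama's theorem \cite[V.1.11]{N04}; see \cite[Proposition 3.3.2]{BCHM10}. If it is not pseudo-effective, then $X_\infty$ has a covering family of curves of negative canonical degree \cite{BDPP13}. If $K_{X_\infty}\equiv N_\sigma(K_{X_\infty})$, then $X_\infty$ has a minimal model with numerically trivial canonical divisor \cite{Dru11,Gon11}. General complete intersection curves on that model give a covering family of canonical degree zero on $X_\infty$. In the last two cases the covering family specializes to $X$, which contradicts the bigness of $K$.
\end{proof}

\begin{lemma}\label{finite}
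If $X_\infty$ is of general type, then there are fixed $r,l_0\geq2$ such that $H^0(X,rK)\cdot H^0(X,lK)=H^0(X,(l+r)K)$ for all $l\geq l_0$.
\end{lemma}

\begin{proof}
The variety $X_\infty$ has a canonical model \cite{BCHM10}. After blowing up $X_\infty$, we may therefore assume $rK\sim M+E$, where $|M|$ defines a morphism $\phi:X\to\bP^N$ which is birational onto its image, and $E\geq0$ is $\phi$-exceptional. Then every member of $|lK|$ contains $\frac lrE$. Hence
$$H^0(X,(sr+j)K)=H^0(\bP^N,(\phi_*\omega_X^j)(s))\qquad(s\geq0,\ 0\leq j<r).$$
The sheaves $\phi_*\omega_X^j$ have bounded regularity, and the lemma follows.
\end{proof}

\subsection{Hara's surjectivity.}
Let $G$ be a reduced simple normal crossing divisor on a smooth projective $d$-fold over $k$. For a $\bQ$-divisor $L$ with fractional part supported on $G$, put $\mathcal H^j(L)=\Omega^j(\log G)(\lceil L\rceil-G)$. We need two results of Hara \cite[Lemma 3.3 and Corollary 3.8]{Har98}.
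\begin{itemize}
\item[(H1)] The sheaves $\Fr_*\mathcal H^j(pL)$ form a twisted logarithmic de Rham complex with cohomology sheaves $\mathcal H^j(L)$. The resulting map $\Fr_*\mathcal H^d(pL)\to\mathcal H^d(L)$ is the trace.
\item[(H2)] If $L$ is ample, $p>d$, and the pair lifts to the Witt vectors of length two, then $H^s(\mathcal H^j(L))=0$ for $s+j>d$.
\end{itemize}

\begin{lemma}\label{hara}
Let $(X,G,L)$ be a bounded sequence of such triples, with $L$ ample. Then, for almost all $i$, the map
$$\Tr^e:H^0(X,K+\lceil qL\rceil)\to H^0(X,K+\lceil L\rceil)$$
is surjective for all $e$.
\end{lemma}

\begin{proof}
The pair lifts because $\Lambda$ is smooth over $\bZ$. By bounded regularity there is a fixed $N_0$ such that the $\mathcal H^j(NL)$ have no higher cohomology for $N\geq N_0$. We may assume $p>\max\{N_0,d\}$.

Let $L'=p^{e'}L$ with $e'\geq0$. Let $\mathcal B^j\subset\mathcal Z^j$ be the boundaries and cycles of the complex in (H1) for $L'$. We have exact sequences
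$$0\to\mathcal B^j\to\mathcal Z^j\to\mathcal H^j(L')\to0,\qquad 0\to\mathcal Z^j\to\Fr_*\mathcal H^j(pL')\to\mathcal B^{j+1}\to0.$$
Starting from $\mathcal B^0=0$ and using (H2), we get $H^{d+1-j}(\mathcal B^j)=0$ for $j\leq d$ by induction. Thus $H^1(\mathcal B^d)=0$, and $H^0(K+\lceil pL'\rceil)\to H^0(K+\lceil L'\rceil)$ is onto. Now compose these maps.
\end{proof}

\section{A fibration theorem}

Let $f:V'\to T$ be a smooth projective morphism of smooth varieties defined over $k_0$, with $V'$ birational to $V$. The map $V'\dashrightarrow V$ is defined in codimension one, so $R_l\subset H^0(V',lK_{V'})$.

Let $X$ be the fiber over a generic point $t$, and let $z_1,\dots,z_c$ be local coordinates at $t$. We identify $\omega_{V'}|_X$ with $\omega_X$ by means of $dz_1\wedge\dots\wedge dz_c$. Put $S_l=H^0(X,lK_X)$, and let $W_l\subset S_l$ be the image of $R_l$.

Order the exponents in $\bZ_{\geq0}^c$ by total degree and then lexicographically. The ideals $(z^\beta\mid\beta\succeq\alpha)$ filter $\omega_{V'}^l$ near $X$, with graded pieces $z^\alpha\omega_X^l$. We write
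$$s=z^\alpha u+\cdots$$
if $s$ lies in the step indexed by $\alpha$ and has class $z^\alpha u$ there, where $u\in S_l$. This notation is compatible with products.

\begin{thm}\label{fibration}
Let $V$ be a sequence of smooth projective $n$-folds of general type over uncountable algebraically closed fields. Assume that $p\to\infty$, that $\max\{\vol(V),p_g(V)\}\to\infty$, and that $\varepsilon$ is bounded. Then there are integers $m\geq2$ and morphisms $f:V'\to T$ as above, with connected fibers of dimension $0<d<n$, such that the following hold for any choice of generic points $t$.
\begin{itemize}
\item[(1)] The sequence $X$ is bounded, and $W_l$ defines a birational map for all $l\geq m$.
\item[(2)] There are bounded sequences of rational functions $\xi_1,\dots,\xi_{d+1}$ generating $k(X)$, and $0\neq u_0\in W_m$, with $u_0\xi_\iota\in W_m$ for all $\iota$.
\item[(3)] For every fixed $C$, the sequence $\max_{l\leq Cm}\dim W_l$ is bounded.
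\item[(4)] There is a fixed $\rho$ such that, for every generic point $y\notin X$, some section in $R_{\rho m}$ vanishes on $X$ but not at $y$.
\item[(5)] There are $j\to\infty$ and $0\neq w\in W_m$ such that, for every $\beta\in\{0,\dots,j\}^c$, there is a section $s_\beta=z^\beta w+\cdots$ in $R_m$.
\end{itemize}
\end{thm}

The coordinates in (5) are chosen in the proof. The sequence $m$ is not yet claimed to be bounded.

\begin{proof}
{\em Step 1.} The choice of scale.

Let $m_0$ be the least integer with $m_0-1>2(n+2)/\varepsilon$, and put $m=(n+1)m_0$. By Lemma \ref{jets}(2), $\varphi_l$ is birational for $l\geq m_0$. It is then an embedding on an open set defined over $k_0$, which contains all generic points.

The sequence $m_0\varepsilon$ is bounded, so $b(h/m_0)>0$ for every large fixed integer $h$. By counting conditions, for each fixed $h$ there is a nonzero section with $\mu_x\geq h$, because $\vol(V)$ or $p_g(V)$ tends to infinity. Hence $b(h/m_0)<n$. Fix $h$ so that the value $d$ taken by $b(h/m_0)$ for almost all $i$ is maximal. Put
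$$c=n-d,\qquad \tau_0=h/m_0,\qquad C_0=n+2h.$$
By the diagonal principle there are $\tau_1\geq\tau_0$ with $m_0\tau_1\to\infty$ and
$$b(\tau_0)=b(\tau_2)=d,\qquad\text{where }\tau_2=\tau_0+C_0\tau_1.$$

{\em Step 2.} The subvarieties $Z_x$.

Let $x$ be generic, and let $Z$ be a $d$-dimensional component of $B_x(\tau_0)$ through $x$. It is also a component of $B_x(\tau_2)$. Let $Z^\circ$ be the set of smooth points of $Z$ which lie on no other component of $B_x(\tau_2)$.

For a generic point $y\in Z^\circ$, Lemma \ref{compare} gives
\begin{equation}\label{spread}
\mu_x(s)\geq\tau_2\ \Longrightarrow\ \mu_y(s)\geq\tau_1.
\end{equation}
Hence $B_y(\tau_0)\subset B_y(\tau_1)\subset B_x(\tau_2)$. As $\dim_yB_y(\tau_0)=d$, the set $B_y(\tau_0)$ equals $Z$ near $y$. By conjugation, $B_x(\tau_0)$ has a unique component $Z_x$ through $x$ for every generic $x$, and
\begin{equation}\label{same}
Z_y=Z_x=Z\quad\text{for all generic }y\in Z^\circ.
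\end{equation}
A section in $R_l$ of order at least $l\tau_0$ at $x$ vanishes on $Z$. Therefore, for every positive integer $C$,
\begin{equation}\label{rank}
\dim R_l|_Z\leq\binom{Ch+n}{n}\qquad(l\leq Cm_0).
\end{equation}
Let $\rho$ be the right side for $C=n+1$.

\medskip
{\em Step 3.} Transversal jets and the degree of $Z$.

Take very general $g_1,\dots,g_d\in R_{m_0}$, and let $Y$ be their zero scheme. The corresponding linear space meets $\overline{\varphi_{m_0}(Z)}$ transversally, in the image of a set $\Sigma\subset Z^\circ$ of generic points. Along $\Sigma$, the scheme $Y$ is smooth of dimension $c$ and transversal to $Z$. We claim that, for every fixed $\nu$,
\begin{equation}\label{transversal}
R_m\to\bigoplus_{y\in\Sigma}\OO_{Y,y}/\fm_y^\nu\quad\text{is surjective.}
\end{equation}

Apply Lemma \ref{interpolate}(2) to $g_1,\dots,g_d$ together with sections $s_\iota$ cutting out $B_x(\tau_2)$. The ideal is $\fc=(g_1,\dots,g_d)+\fm_y^\nu$ at each $y\in\Sigma$. In a monomial outside $\fc^{[q]}$, each $g_\iota$ has exponent less than $q$. By \eqref{order} and \eqref{spread}, its factors $s_\iota$ have total degree less than $q(n+\nu)/\tau_1\leq qm_0$. So we can take $\alpha=(d+1)m_0<m-1$, which proves the claim.

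For $\nu=1$, together with \eqref{rank}, it gives
\begin{equation}\label{degree}
\deg\overline{\varphi_{m_0}(Z)}=|\Sigma|\leq\rho.
\end{equation}

{\em Step 4.} Separability.

Let $E\subset R_m$ be the space of sections of order at least $m\tau_0$ at $x$, and let $\mathcal B\supset Z$ be its base scheme. Both are defined over $k_0(x)$, and $E$ has codimension at most $\rho$.

Take $y\in\Sigma$. By \eqref{transversal}, the ring $\OO_{\mathcal B\cap Y,y}/\fm_y^{\rho+1}$ has length at most $\rho$. By Nakayama's lemma the same holds for $\OO_{\mathcal B\cap Y,y}$. Thus $g_1,\dots,g_d$ is a system of parameters of $\OO_{\mathcal B,y}$ of multiplicity at most $\rho$. It follows that $Z$ is a component of $\mathcal B$, and that $\mathcal B$ has multiplicity at most $\rho$ along it.

Let $\mathcal Z$ be the reduced component of $\mathcal B$ over $k_0(x)$ whose base change to $k$ contains $Z$. As $Z=Z_x$ is invariant under $\operatorname{Aut}(k/k_0(x))$, the support of $\mathcal Z_k$ is $Z$. The multiplicity of $\mathcal Z_k$ along $Z$ is a power of $p$, and it is at most $\rho<p$. So $\mathcal Z_k$ is generically reduced. It has no embedded points, so $\mathcal Z_k=Z$.

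The Hilbert point of $Z$ therefore has a residue field $\bL$ with $k_0\subset\bL\subset k_0(x)$, and $Z$ descends to a geometrically integral $\bL$-variety $Z_\bL$. The inclusion $\bL\subset k_0(x)$ defines a dominant rational map $V\dashrightarrow T$ over $k_0$, which sends a generic point $y$ to $[Z_y]$. By \eqref{same}, the closure of its fiber through $x$ has support $Z$. Hence $k_0(x)$ has transcendence degree $d$ over $\bL$. So $x$ lies over the generic point of $Z_\bL$, and $\bL(Z_\bL)=k_0(x)\cong k_0(V)$.

\medskip
{\em Step 5.} Proof of (1)--(4).

By \eqref{degree}, the composition of $\varphi_{m_0}$ with a general linear projection maps $Z_\bL$ birationally onto a geometrically integral hypersurface of degree at most $\rho$ in $\bP^{d+1}_\bL$. These hypersurfaces form a bounded sequence over the fields $\bL$. Resolving its limit gives a bounded sequence of smooth projective models of $Z_\bL$. Spread them out over a smooth open subset of $T$ to obtain $f:V'\to T$.

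Every generic $t$ is $f(x)$ for a generic $x$, and then $X$ is birational to $Z_x$. This proves (1). For (2), take the affine coordinates of the hypersurface, and let $u_0$ be the $(n+1)$-st power of their common denominator. Statement (3) follows from \eqref{rank}. In (4) we have $\varphi_{m_0}(y)\notin\overline{\varphi_{m_0}(Z)}$. By \eqref{degree}, some hypersurface of degree $\rho$ contains $\varphi_{m_0}(Z)$ and misses $\varphi_{m_0}(y)$. Take the $(n+1)$-st power of its equation.

\medskip
{\em Step 6.} Proof of (5).

After shrinking $T$, we have \'etale coordinates $\zeta_1,\dots,\zeta_c$ on $T$ and a frame of the subbundle of $f_*\omega_{V'}^m$ generated by $R_m$, all defined over $k_0$. The fiber of this subbundle at $t$ is $W_m$. Put $z=\zeta-\zeta(t)$. Each $s\in R_m$ has a Taylor expansion $\sum z^\beta s^{(\beta)}$ with $s^{(\beta)}\in W_m$. Define
$$W^\alpha=\{s^{(\alpha)}\mid s\in R_m,\ s^{(\beta)}=0\text{ for all }\beta\prec\alpha\}.$$
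Let $\mathbf e_\kappa$ be the $\kappa$-th unit vector. We claim that
\begin{equation}\label{down}
W^\alpha\subset W^{\alpha-\mathbf e_\kappa}\qquad\text{if }0<\alpha_\kappa<p.
\end{equation}

The conditions defining $W^\alpha$ are linear over $k_0(t)$. So it suffices to consider $s=\sum\lambda_\iota s_\iota$, with $\lambda_\iota\in k_0(t)$ and $s_\iota$ defined over $k_0$. Let $\partial$ be the derivation $\partial/\partial\zeta_\kappa$ of $k_0(t)\cong k_0(T)$, and put $\tilde s=\sum(\partial\lambda_\iota)s_\iota$. In the chosen frame, the Leibniz rule gives
$$\tilde s^{(\beta)}=\partial(s^{(\beta)})-(\beta_\kappa+1)s^{(\beta+\mathbf e_\kappa)}.$$
Thus $s=z^\alpha u+\cdots$ implies $\tilde s=-\alpha_\kappa z^{\alpha-\mathbf e_\kappa}u+\cdots$. This proves \eqref{down}.

Now fix $j$, and fix $\nu>c!\,c\rho j$. For $y\in\Sigma$, the map $R_m\to\OO_{Y,y}/\fm_y^\nu$ depends only on the coefficients $s^{(\alpha)}$ with $|\alpha|<\nu$. By \eqref{transversal},
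$$\sum_{|\alpha|<\nu}\dim W^\alpha\geq\binom{\nu+c-1}{c}\geq\frac{\nu^c}{c!}.$$
Exponents with some entry less than $j$ contribute at most $c\rho j\nu^{c-1}$. So $W^\alpha\neq0$ for some $\alpha$ with all entries at least $j$ and $|\alpha|<\nu<p$. By \eqref{down}, any nonzero $w\in W^\alpha$ works for this $j$. The diagonal principle gives (5).
\end{proof}

\section{An extension theorem--The proof of Theorem \ref{key}}

We first study subalgebras that are almost stable under the trace. Let $X$ be a smooth projective $d$-fold with $K=K_X$, and let $W\subset S=\bigoplus H^0(X,lK)$ be a graded subalgebra. Let $w,w'\in W$ be nonzero homogeneous elements of coprime positive degrees. For a rational $\theta>0$, put
$$D=\theta\dv(w),\qquad\delta=\theta\deg w,\qquad\text{so that }D\sim_\bQ\delta K.$$
Let $\cT_l(w,\theta)\subset S_l$ be the span of all $\Tr^e(w^{\lceil\theta q\rceil}g)$, where $e\geq1$, $g\in W$, and the argument is homogeneous of degree $1+q(l-1)$. We call $W$ {\em $(w,\theta)$-stable} if $\cT_l(w,\theta)\subset W_l$ for all $l\geq2$. The space $\cT_l(w,\theta)$ does not depend on the smooth model $X$. It can only shrink when $\theta$ increases.

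Fix a reduced divisor $G$ containing the support of $\dv(ww')$. Write $S_l(\Theta)$ for the space of sections in $S_l$ with divisor at least $\Theta$. Let $\lambda\in\bQ_{>0}$, and let $\Theta\geq0$ be a $\bQ$-divisor supported on $G$. We call $(\lambda,\Theta)$ {\em admissible} if, for every rational $\eta>0$,
$$S_{N\lambda}\big(N(\Theta+\eta G)\big)\subset W\quad\text{for all sufficiently divisible }N.$$
Admissibility is preserved when the pair is multiplied by a positive rational number, and when $\Theta$ is increased along $G$.

\begin{lemma}\label{siu}
Let $(\lambda,\Theta)$ be admissible, and assume that $l=\lambda+\delta+1$ is an integer.
\begin{itemize}
\item[(1)] For every rational $\eta>0$ and all $e\gg0$,
$$\Tr^e S_{1+q(l-1)}\big(q(\Theta+D+\eta G)\big)\subset\cT_l(w,\theta).$$
\item[(2)] If $W$ is $(w,\theta)$-stable and $\lambda K-\Theta-(d+1)H$ is ample for a very ample $H$, then $(l,\Theta+D)$ is admissible.
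\end{itemize}
\end{lemma}

\begin{proof}
(1) Choose $N_0$ so that $S_{N\lambda}(N(\Theta+\frac\eta2G))\subset W$ whenever $N_0\mid N$. As the degrees of $w$ and $w'$ are coprime, for large $q$ we can write
$$1+q(l-1)=(\lceil\theta q\rceil+a_1)\deg w+a_2\deg w'+N\lambda,$$
where $N_0\mid N$, $a_1,a_2\geq0$, and $a_1$, $a_2$, $N-q$ are bounded independently of $q$. For $q\gg0$, every section in $S_{1+q(l-1)}(q(\Theta+D+\eta G))$ is then the product of $w^{\lceil\theta q\rceil+a_1}(w')^{a_2}$ and a section in $S_{N\lambda}(N(\Theta+\frac\eta2G))$.

(2) Put $\Gamma=\Theta+D+\eta G$ with $\eta$ small. Apply Lemma \ref{generate} with $P=(l-1)K-H$ and a large $q\geq1/\eta$. We obtain a space $E$ generating $\fb\otimes\OO_X(lK-H)$. Since $s\Tr^e(\sigma)=\Tr^e(s^q\sigma)$, part (1) gives $H^0(H)\cdot E\subset W_l$.

The system $H^0(H)\cdot E$ embeds the blow-up of $\fb$ in a projective space. So for $N\gg0$ its $N$-th power contains $H^0(X,\fb^N\otimes\OO_X(NlK))$. If also $q\mid N$, we conclude that
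$$W_{Nl}\supset S_{Nl}\big(\tfrac Nq\lceil q\Gamma\rceil\big)\supset S_{Nl}\big(N(\Theta+D+2\eta G)\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Suppose that the theorem fails, and let $V=V_i$ be a counterexample for $\fN=i$. We show that the conclusion holds for almost all $i$, with $T\setminus T_1$ the set of generic points.

If $\varepsilon\to\infty$, take $V'=T=V$ and use Lemma \ref{jets}(2). Otherwise Theorem \ref{fibration} applies, and we keep its notation. It suffices to prove (1) and (2) for an arbitrary sequence of pairs $X\neq X'$ of fibers over generic points.

\medskip
{\em Step 1.} Lifting traces from the fiber.

Fix $\theta>0$ and $\nu\geq1$. Let $s\in R$ be homogeneous with $v=s|_X\neq0$. We claim:
\begin{quote}
$(*)$ For $l\geq2$, $|\alpha|<\nu$ and $u\in\cT_l(wv,\theta)$, there is a section $z^\alpha u+\cdots$ in $R_l$ whose order along $X'$ is at least $\theta\ord_{X'}(s)-n$.
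\end{quote}
We may assume $u=\Tr^e((wv)^{\lceil\theta q\rceil}g|_X)$ with $g\in R$. As $j\to\infty$, we have $j\theta\geq\nu$. So $\gamma=q\alpha+(q-1)\mathbf1$ is a sum of $\lceil\theta q\rceil$ vectors $\beta\in\{0,\dots,j\}^c$. The product of the corresponding $s_\beta$ is a section $\sigma=z^\gamma w^{\lceil\theta q\rceil}+\cdots$. Complete $z$ to local coordinates on $V'$. Then \eqref{trace} gives
$$\Tr^e(\sigma s^{\lceil\theta q\rceil}g)=z^\alpha u+\cdots,$$
because $\gamma'\mapsto(\gamma'+\mathbf1)/q-\mathbf1$ preserves the order of exponents. The estimate along $X'$ follows from \eqref{order}.

Taking $\alpha=0$, we see that $W$ is $(wv,\theta)$-stable for every fixed $\theta>0$.

\medskip
{\em Step 2.} A first admissible pair.

By Theorem \ref{fibration}(1), $X$ is of general type. Take $A$ as in Lemma \ref{growth}, and put $A_0=(d+3)A$. On $X_\infty$, a basis of $H^0(A_0)$ is proportional to a tuple of polynomials in $\xi_1,\dots,\xi_{d+1}$, of degree at most some fixed $C$. By Theorem \ref{fibration}(2), there is a nonzero rational section $u_1$ of $CmK-A_0$ with $u_1H^0(A_0)\subset W_{Cm}$. It is regular because $|A_0|$ is free.

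Put $\Theta_0=\dv(u_1)$. Since $H^0(A_0)^N=H^0(NA_0)$ for $N\gg0$, we have
\begin{equation}\label{start}
S_{NCm}(N\Theta_0)\subset W\quad(N\gg0),\qquad CmK-\Theta_0\sim(d+3)A.
\end{equation}

{\em Step 3.} The sequence $m$ is bounded.

Suppose $m\to\infty$. By Lemma \ref{growth} and Theorem \ref{fibration}(3), we can fix $r\geq1$ with
\begin{equation}\label{toobig}
h^0(X,rK+A)>\dim W_l\quad\text{for all }l\leq(C+1)m.
\end{equation}
Put $\delta=\lceil m/(2r+2)\rceil$ and $\theta=\delta/m$. Then $W$ is $(w,\theta)$-stable by Step 1, and $(r+1)(1+\delta)\leq m$.

Choose $0\neq w'\in W_{m+1}$ and a basis of $H^0(rK+A)$. Let $G$ contain the supports of $\Theta_0$, of $\dv(ww')$, and of the divisors of this basis. In this step $G$ need not be bounded. For a basis element $u$ and $0\leq\kappa\leq r$, consider
$$(\lambda_\kappa,\Theta_\kappa)=\Big(Cm+\kappa(1+\delta),\ \Theta_0+\kappa D+\frac\kappa r\dv(u)\Big).$$
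We have $\lambda_\kappa K-\Theta_\kappa\sim_\bQ(d+3-\kappa/r)A$. By \eqref{start} and Lemma \ref{siu}(2), all these pairs are admissible.

Put $l=\lambda_r+\delta+1\leq(C+1)m$, and
$$\Gamma=\Theta_0+(r+1)D+\eta G,\qquad P=(l-1-r)K-A.$$
Then $P-\Gamma\sim_\bQ(d+2)A-\eta G$. For each $i$, choose $\eta$ small and $e$ large. Lemma \ref{generate} gives $\sigma\in H^0(K+qP-\lceil q\Gamma\rceil)$ with $\Tr^e(\sigma)\neq0$. By Lemma \ref{siu}(1) applied to $(\lambda_r,\Theta_r)$,
$$u\Tr^e(\sigma)=\Tr^e(u^q\sigma)\in W_l$$
for every basis element $u$. This contradicts \eqref{toobig}.

\medskip
{\em Step 4.} Proof of (1).

We may now regard $m$ as fixed. Since $|mK|$ is birational on $X$, it is birational on $X_\infty$. So $X_\infty$ is of general type, and $r_s(X_\infty)\leq r_d$ by the Lefschetz principle. Hence $|lK|$ is birational on $X$ for the finitely many $l$ with $r_d\leq l<m$. For $l\geq m$ it is birational by Theorem \ref{fibration}(1). Thus $r_s(X)\leq r_d$.

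If $p_g(V)>0$, then $W_1\neq0$. So $p_g(X_\infty)>0$, and the same argument gives $r_s(X)\leq r_d^+$. The degree bound holds because $X$ is bounded.

\medskip
{\em Step 5.} Traces give all pluricanonical forms on $X$.

Fix $l\geq2$, and let $0\neq v\in W$ be homogeneous of bounded degree. We claim that
\begin{equation}\label{all}
\cT_l(wv,\theta)=S_l\quad\text{for all sufficiently small fixed }\theta>0.
\end{equation}
We use the notation of Lemma \ref{siu} with $wv$ in place of $w$, and with a nonzero $w'\in W$ of degree $\deg(wv)+1$. It suffices to show that $\cT_l(wv,\theta)$ contains each member $u$ of a basis of $S_l$. Put $\Delta=\dv(u)$.

The sections $u,u_1,w,v,w'$ have bounded degrees, so they have limits. Take a log resolution $\pi$ of their divisors on $X_\infty$, and an effective exceptional $\bQ$-divisor $E$ with $\frac1{Cm}\pi^*A_0-E$ ample. Let $K_\pi$ be the relative canonical divisor, and put
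$$\Theta_*=\tfrac1{Cm}\pi^*\Theta_0+K_\pi+E.$$
For the rest of this step, replace $X$ by the new model and compute $D$ and $\Delta$ there. Then $K-\Theta_*$ is ample, and $(1,\Theta_*)$ is admissible by \eqref{start}. We can take for $G$ a bounded simple normal crossing divisor containing the supports of $\Theta_*$, $\Delta$ and $\dv(wvw')$. Fix $\theta$ so small that $\delta<1$ and all coefficients of $lD$ are less than $1/2$.

For rational $\alpha>0$ and $\beta\geq0$, consider the pair
$$\Pi(\alpha,\beta)=(\lambda,\Theta)=\big(\alpha+\beta(1+\delta),\ \alpha\Theta_*+\beta(D+\Delta/l)\big).$$
It satisfies $\lambda K-\Theta\sim_\bQ\alpha(K-\Theta_*)$. Fix a very ample $H$ and an $\alpha_0>0$ with $\alpha_0(K-\Theta_*)-(d+1)H$ ample.

Suppose that $\Pi(\alpha,\beta)$ is admissible. Since $\lambda\geq\alpha$, we can rescale it so that $\alpha_0\leq\alpha\leq\alpha_0+1$ and $\lambda+\delta\in\bZ$. By Lemma \ref{siu}(2), $\Pi(\alpha,\beta+1)$ is then admissible. This operation raises $\beta/\alpha$ by at least $1/(\alpha_0+1)$. Starting from $\Pi(1,0)$, we obtain admissible pairs with $\beta/\alpha$ arbitrarily large.

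After a last rescaling, we have an admissible pair $(\lambda,\Theta)=\Pi(\alpha,\beta)$ with $\lambda=l-1-\delta$, where $\alpha,\beta$ are fixed and all coefficients of $\alpha\Theta_*$ are less than $1/4$. Put
$$\Gamma=\Theta+D+2\eta G,\qquad L=(l-1)K-\Gamma\sim_\bQ\alpha(K-\Theta_*)-2\eta G.$$
For a small fixed $\eta$, the divisor $L$ is ample. Also $\lfloor\Gamma\rfloor\leq\Delta$, because $\beta\leq l-1$. Hence $u\in S_l(\lfloor\Gamma\rfloor)=H^0(K+\lceil L\rceil)$.

By Lemma \ref{hara}, for every $e$ the section $u$ is the trace of an element of $S_{1+q(l-1)}(\lfloor q\Gamma\rfloor)$. For $q\geq1/\eta$ we have $\lfloor q\Gamma\rfloor\geq q(\Theta+D+\eta G)$. So Lemma \ref{siu}(1) gives $u\in\cT_l(wv,\theta)$, which proves \eqref{all}.

Now take $s=v=1$ in $(*)$ and \eqref{all}, and argue along the filtration by the $z^\alpha$. For all fixed $l\geq2$ and $\nu\geq1$, we find that
\begin{equation}\label{one}
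R_l\to H^0(\omega_{V'}^l/\cI_X^\nu\omega_{V'}^l)\quad\text{is surjective.}
\end{equation}
The same holds for $X'$.

\medskip
{\em Step 6.} A section separating $X$ from a thickening of $X'$.

Let $x\in X$ be a generic point of $V$, and put $l_1=\rho m$. Among the sections in $R_{l_1}$ which do not vanish at $x$, choose $s_0$ with the largest order $\mu$ along $X'$. By Theorem \ref{fibration}(4), $\mu\geq1$. For each fixed $\nu$ we construct $s\in R_{2l_1}$ with $s(x)\neq0$ and $\ord_{X'}(s)\geq\nu$.

If $\mu\geq\nu$, take $s=s_0^2$. Otherwise, let $z'_1,\dots,z'_c$ be coordinates at $f(X')$. By base change we can write $s_0=\sum z'_\kappa g_\kappa$, with local sections $g_\kappa$ of $f_*\omega_{V'}^{l_1}$. By \eqref{one} for $X'$, there are $\sigma_\kappa,\sigma'_\kappa\in R_{l_1}$ with
$$\sigma_\kappa\equiv g_\kappa,\qquad \sigma'_\kappa\equiv z'_\kappa s_0\pmod{\cI_{X'}^\nu}.$$
Each $\sigma'_\kappa$ has order greater than $\mu$ along $X'$, so it vanishes at $x$. Thus $s=s_0^2-\sum\sigma_\kappa\sigma'_\kappa$ has the required properties.

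By the diagonal principle, there is a sequence $s\in R_{2l_1}$ with $v=s|_X\neq0$ and $\ord_{X'}(s)\to\infty$.

\medskip
{\em Step 7.} Proof of (2).

Apply \eqref{all} and $(*)$ with this $s$ and with $\nu=a$. For each fixed $l\geq2$ we obtain the following statement: for all $|\alpha|<a$ and $u\in S_l$, there is a section $z^\alpha u+\cdots$ in $R_l$ of order at least $a$ along $X'$.

Take $r$ and $l_0$ from Lemma \ref{finite}. For almost all $i$, the statement holds for all $2\leq l\leq l_0+r$ at once. In particular $W_r=S_r$. Multiplying by sections in $R_r$, we extend the statement to all $l\geq2$. So, for every $l\geq2$, the sections in $R_l$ which vanish modulo $\cI_{X'}^a$ map onto $H^0(\omega_{V'}^l/\cI_X^a\omega_{V'}^l)$. Exchanging $X$ and $X'$ completes the proof.
\end{proof}

\begin{eg}\label{wild}
For every $p\geq5$, the conclusion of Theorem \ref{key} with $n=2$ and $a=2p$ fails in characteristic $p$, however large $\fN$ is.

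Let $Y\to\bP^1$ be a smooth projective model of the map $\mathbb A^2\to\mathbb A^1$, $(x,y)\mapsto y^2-x^p$. Its general fiber $F$ is a cuspidal rational curve of arithmetic genus $(p-1)/2\geq2$. Let $C\to\bP^1$ be a double cover branched at $2r$ general points. The surface $Y\times_{\bP^1}C$ has only $A_{p-1}$ singularities. Its minimal resolution $V$ therefore has $\vol(V)\geq\vol(K_Y+rF)$, which tends to infinity with $r$.

Since $h^0(F,\omega_F^2)<2p$, the map $H^0(2K_V)\to\OO_V/\fm_x^{2p}$ is not onto at a general point $x$. This excludes $d=0$. If $d=1$, the fibers of $f$ are smooth curves of genus at least $2$, and their genus is bounded independently of $r$. For $r\gg0$ they cannot dominate $C$. They are then birational to fibers of $V\to C$, which are rational. This is a contradiction.
\end{eg}

\section{The proofs of Theorems \ref{main}, \ref{equality} and Corollary \ref{hodge}}

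\begin{proof}[Proof of Theorem \ref{main}]
We may extend $k$ and assume that it is uncountable. Take $\fN(n)=\fN(n,2)$ and apply Theorem \ref{key}. Choose $k_0$ so that $f$ and the closed sets making up $T_1$ are defined over it. Let $l\geq r_{n-1}$ (resp.\ $l\geq r_{n-1}^+$). Then $l\geq2$, and by Theorem \ref{key}(1) the system $|lK_X|$ is birational on the fiber $X$ over any generic point $t$.

The corresponding map is an embedding on an open subset of $X$ defined over $k_0(t)$. This subset contains every generic point of $V$ lying on $X$. By Theorem \ref{key}(2), $R_l$ therefore separates two generic points in the same fiber, as well as two in different fibers. It separates tangent vectors along the fiber and, since $a=2$, those transversal to it. Hence $\varphi_l$ is birational by Subsection \ref{generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equality}]
The reductions in Example \ref{product} show that $r_n$ is at most the supremum of $r_s(X)$. The products $X\times C$ show that this is at most the supremum of $r_s(V)$. By Theorem \ref{main}, the latter is at most $r_n$. The same argument applies to $r_n^+$.
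\end{proof}

\begin{proof}[Proof of Corollary \ref{hodge}]
Otherwise there is a sequence $V$ with $p\to\infty$ and $r_s(V)>r_{n-1}$, along which one of the listed invariants tends to infinity. By Theorem \ref{main}, $\vol(V)$ is bounded. By Theorem \ref{equality}, $\varphi_{r_n}$ is birational, and its image has degree at most $r_n^n\vol(V)$. As in Step 5 of the proof of Theorem \ref{fibration}, $V$ is birational to a bounded sequence of smooth projective varieties. The numbers $h^0(\Omega^j)$ and $h^j(\OO)$ are birational invariants of smooth projective varieties; for the latter see \cite{CR11}. So all the listed invariants are bounded, a contradiction.
\end{proof}

\end{document}
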